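\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathbb E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\tp}{^{\mathsf T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\avg}{avg}

\title{Sharp constants for quasi-random quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to a factor $1+o(1)$, the least maximum modulus on the polydisk of a quadratic polynomial with unit coefficients. It is $n^{3/2}$ for $n\times n$ bilinear forms and $\frac12n^{3/2}$ for the complete graph. The lower bound is a sharp inequality that holds for arbitrary coefficients. Over the reals the bilinear problem is the Gale--Berlekamp game, whose asymptotic constant was placed between $\sqrt{2/\pi}=0.797\ldots$ and $1$ in 1971. We show that it lies between $0.930$ and $0.979$, so neither classical bound is the truth. The lower bounds come from a message passing iteration that can be analyzed for every matrix, with no randomness or spectral hypothesis. The real upper bound comes from a randomized recursive construction of Hadamard matrices.
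\end{abstract}

\maketitle

\section{Introduction}

Let $\K$ be $\R$ or $\C$ and let $\B$ be its closed unit ball. A \emph{unit} is a scalar of modulus $1$. For a polynomial $h$ over $\K$ in $n$ variables, $\|h\|_\K$ is the maximum of $|h|$ on $\B^n$, and $\|h\|_1$ is the sum of the moduli of its coefficients. Given a set $U$ of multilinear monomials, let $\mathcal L_{U,\K}$ be the family of \emph{Littlewood polynomials} having unit coefficients on $U$ and no other terms. We study
\[ N_\K(U)=\min_{h\in\mathcal L_{U,\K}}\|h\|_\K . \]

Kalai and Schulman~\cite{KS} proved that in bounded degree $N_\R(U)$ has the order of $\sum\sqrt{u_i}$, where $u_i$ counts the monomials containing the $i$th variable. Their model was a question of Erd\H os on univariate polynomials, in which the issue is the leading constant. We address the leading constant in degree two, where $U$ is a graph. Put
\[ \kappa_\C=1,\qquad \kappa_\R=\frac23+\frac2\pi\Bigl(\sqrt3-\ln(2+\sqrt3)\Bigr)=0.9309\ldots \]

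\begin{theorem}\label{main}
\emph{(a)} For every $\ep>0$ there is a $\Delta_0$ such that the following holds for all $\Delta\ge\Delta_0$. If $h$ is a homogeneous quadratic polynomial over $\K$, in any number of variables, and each variable occurs in at most $\Delta$ monomials, then
\[ \|h\|_\K\ge(\kappa_\K-\ep)\,\frac{\|h\|_1}{\sqrt\Delta}. \]

\emph{(b)} The constant $\kappa_\C=1$ is optimal, and
\[ N_\C(K_{n,n})=(1+o(1))\,n^{3/2},\qquad N_\C(K_n)=(\tfrac12+o(1))\,n^{3/2}. \]

\emph{(c)} Over the reals,
\[ (\kappa_\R-o(1))\,n^{3/2}\le N_\R(K_{n,n})\le(0.979+o(1))\,n^{3/2}. \]
\end{theorem}

For a regular graph of large degree, (a) reads
\[ N_\K(U)\ge\bigl(\tfrac12\kappa_\K-o(1)\bigr)\sum\sqrt{u_i}. \]
The constant in~\cite{KS} for degree two, which holds for all graphs, is about $0.03$. Since (a) allows arbitrary coefficients, it also shows, together with (b), that the Sidon constant $\sup\|h\|_1/\|h\|_\C$ is $(1+o(1))\sqrt n$. This holds both for quadratic forms in $n$ variables and for $n\times n$ bilinear forms.

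Parts (b) and (c) show that the real and complex answers differ. We do not determine the real constant, and our results are confined to degree two.

\section{Background and related literature}

\subsection{The classical bounds}
The number $N_\R(K_{n,n})$ is the minimum over sign matrices $A$ of the maximum of $y\tp Ax$ over sign vectors. This is the Gale--Berlekamp game. A random $x$ followed by the best $y$ gives the lower bound $(\sqrt{2/\pi}-o(1))n^{3/2}$, and the operator norm of a Hadamard matrix gives the upper bound $(1+o(1))n^{3/2}$; see~\cite{BS,GW}. Over $\C$ the same arguments give the constants $\sqrt\pi/2=0.886\ldots$ and $1$. The upper bound is extended to multilinear forms in~\cite{PR}, and the worst finite size is identified in~\cite{NPRS}. We know of no earlier improvement of these asymptotic constants.

In one variable the answer to Erd\H os's question is $1+o(1)$ times the trivial lower bound. This is due to Kahane~\cite{Kah} for complex coefficients and to the recent preprint~\cite{OAI} for signs. There the difficulty lies in the construction. In Theorem~\ref{main}(b) it lies in the lower bound.

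\subsection{Quasi-random graphs}
As explained in~\cite{KS}, $N_\R(K_n)$ measures how quasi-random a graph on $n$ vertices can be. Paley graphs give $N_\R(K_n)\le(\frac12+o(1))n^{3/2}$, and Theorem~\ref{main}(a) gives $N_\R(K_n)\ge0.465\,n^{3/2}$ for large $n$. Ivanisvili~\cite{Iv} asked whether $N_\R(K_n)/n^{3/2}$ converges.

We recall unrefereed online notes on that question, for which we cannot supply a reference, claiming bounds of about $0.433$ and $0.494$. Their upper bound used randomized recursive Hadamard matrices, analyzed by entropy and Schur complements. The idea of using these tools in Section~\ref{upper} should be credited to them. We use none of their statements.

\subsection{Biunimodular vectors}
Idel and Wolf~\cite{IW} showed that every unitary matrix maps some vector of units to a vector of units. Their proof rests on the non-displaceability of the Clifford torus in symplectic topology. It follows that every complex Hadamard matrix defines a bilinear form of norm exactly $n^{3/2}$. This leaves open whether a matrix with non-orthogonal rows can do better. Theorem~\ref{main}(b) says that asymptotically it cannot, and the proof uses no topology.

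\subsection{Spin glasses and message passing}
Theorem~\ref{main}(a) bounds the ground state energy of every Ising or planar spin system of large degree. We borrow several ideas from the study of random systems. Building a low energy state from many martingale increments is due to Subag~\cite{Su} and Montanari~\cite{Mo}. Removing the linear part of an iterate before applying the matrix is the device of orthogonal message passing~\cite{MP}. Gaussian behavior of such iterations for structured matrices is proved in~\cite{DLS,WZF,GJKP}, under hypotheses on the powers of the matrix or on its diagram statistics. Our Wick calculus is close to the tree expansions of~\cite{JP,GJKP} and to the contraction criterion of~\cite{NP}.

An arbitrary matrix can have strongly correlated rows, and then different coordinates of the iterates remain dependent. Our main new step, Lemma~\ref{cov}, chooses a covariance for which this dependence costs nothing.

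\section{Proof of Theorem~\ref{main}: upper bounds}\label{upper}

Throughout, $|v|$ is the Euclidean norm, $\|M\|$ is the operator norm, and $\|\cdot\|_2$ is the Hilbert--Schmidt or $L^2$ norm.

For (b), the symmetric matrix $A=(e^{2\pi ijk/n})$ has norm $\sqrt n$, so $|y\tp Ax|\le n^{3/2}$ on the polydisk. Setting $y=x$, deleting the diagonal and halving gives $N_\C(K_n)\le\frac12(n^{3/2}+n)$.

We turn to (c). Let $r$ be the order of a Hadamard matrix and let $m=2^Lr$. We define a random orthogonal map $H$ of $\R^m$ in $L$ rounds, starting with all coordinates in one block. In each round, apply an independent uniform signed permutation to every block and group its entries into consecutive pairs $(a,b)$. Then replace the block by two blocks, one holding the numbers $(a+b)/\sqrt2$ and the other the numbers $(a-b)/\sqrt2$. Let $R_\ell$ be the composition of the first $\ell$ rounds; its $2^\ell$ output blocks form \emph{level} $\ell$. To obtain $H$, follow $R_L$ by a fixed normalized Hadamard matrix of order $r$ on each block.

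The entries of any one block are scaled signed sums over sets that partition the input coordinates. Hence all entries of $H$ are $\pm m^{-1/2}$.

Put $\cT=\{0,\pm\sqrt2\}$ and $k(v,w)=\exp(-6|v-w|^2)$.

\begin{prop}\label{count}
There is an $L\ge1$ such that, for all large $r$,
\[ \sum_{x\in\cT^m}\ \sum_{y\in\{\pm1\}^m}\E\,k(Hx,y)\le e^{m/20}. \]
\end{prop}

We first deduce the upper bound in (c). For $x=(x',x'')\in\R^{2m}$ put $x_\pm=(x'\pm x'')/\sqrt2$, and let $Ax=(H'x_+,H''x_-)$, where $H',H''$ are independent copies of $H$. Then $\sqrt{2m}\,A$ is a Hadamard matrix. If $x$ is a sign vector, then $x_+$ and $x_-$ lie in $\cT^m$ and have complementary supports, of sizes $j$ and $m-j$ say.

Call a pair of sign vectors \emph{bad} if $y\tp Ax\ge0.979\cdot2m$. A bad pair has $k(Ax,y)\ge e^{-0.504m}$. It also has $0.3<j/m<0.7$, because
\[ y\tp Ax\le\sqrt{2jm}+\sqrt{2(m-j)m}\qquad\text{and}\qquad\sqrt{0.6}+\sqrt{1.4}<1.958 . \]
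For $v\in\cT^m$ the sum $\sum_y\E k(Hv,y)$ depends only on the support size $j$ of $v$. Call it $\phi_j$. The proposition gives $\binom mj2^j\phi_j\le e^{m/20}$. So the expected number of bad pairs is at most
\[ e^{0.504m}\sum_{0.3<j/m<0.7}\binom mj2^m\phi_j\phi_{m-j}\le e^{0.604m}\sum_{0.3<j/m<0.7}\binom mj^{-1}. \]
This tends to $0$, since $-0.3\ln0.3-0.7\ln0.7>0.610$. Thus $N_\R(K_{n,n})\le0.979\,n^{3/2}$ for large $n=2^{L+1}r$. Consecutive Hadamard orders have ratio tending to $1$ (consider $2^a12^b$), and $N_\R(K_{n,n})$ is nondecreasing in $n$. The bound follows for all $n$.

The proposition needs two lemmas. The first says that at some level every block looks Gaussian, once a sparse vector is removed.

Let $\cZ$ be the set of integer vectors of length at most $2\sqrt m$ with at most $\delta m$ nonzero entries. Such vectors have $\ell_1$ norm at most $2\sqrt\delta\,m$, so $|\cZ|\le e^{c(\delta)m}$ with $c(\delta)\to0$ as $\delta\to0$. Let $O$ act by independent Haar orthogonal maps on the blocks of level $\ell$. Call $v$ \emph{$\ell$-round} if, with probability at least $\frac12$, some blockwise signed permutation $\sigma$ satisfies $|Ov-\sigma v|\le\delta\sqrt m$.

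\begin{lemma}\label{round}
For every $\delta\in(0,1)$ there is an $L$ such that the following holds for large $m$ and each $x\in\cT^m$. With probability at least $1-6^{-m}$, there are $\ell<L$ and $z\in\cZ$ for which $R_\ell x-z$ is $\ell$-round.
\end{lemma}

\begin{proof}
For a block of $R_\ell x$, of size $s$, let $\mu$ be the symmetrized empirical law of its entries. Let $\nu$ be the empirical law of the pairs formed from it in the next round. All these laws live on a finite set depending only on $L$.

The permuted block is an i.i.d.\ sample from $\mu$, conditioned on the empirical law of its absolute values. That event has probability at least $m^{-O(1)}$. By the method of types~\cite[Ch.~11]{CT}, a given $\nu$ therefore has conditional probability at most $m^{O(1)}\exp(-\frac s2\mathrm{KL}(\nu\,\|\,\mu\otimes\mu))$. There are $m^{O(1)}$ possible lists of all the $\nu$'s, and $\ln6<2$. So with probability at least $1-6^{-m}$,
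\begin{equation}\label{cost}
\sum_{\ell<L}\avg_\ell\mathrm{KL}(\nu\,\|\,\mu\otimes\mu)\le4,
\end{equation}
where $\avg_\ell$ averages over the blocks of level $\ell$. Assume~\eqref{cost}.

Average each $\nu$ over the group generated by $(a,b)\mapsto(b,a)$ and $(a,b)\mapsto(-a,-b)$. By convexity~\eqref{cost} persists. Now both marginals of $(a,b)\sim\nu$ equal $\mu$, so the divergence is the mutual information $I(a;b)$. Moreover $(a\pm b)/\sqrt2$ have the laws $\mu_\pm$ of the two new blocks.

Add independent standard Gaussians to $a,b$ to get $a',b'$, and let $h(\mu)$ be the differential entropy of $a'$. Joint entropy is invariant under orthogonal maps, so
\[ h(\mu_+)+h(\mu_-)-I(a'+b';a'-b')=2h(\mu)-I(a';b'). \]
The second moments of the $\mu$'s average to at most $2$ on each level. Hence $\avg_\ell h(\mu)$ stays in a fixed interval of length $\frac12\ln3$. Also $I(a';b')\le I(a;b)$. Summing over levels, we find an $\ell<L$ with
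\begin{equation}\label{info}
\avg_\ell\bigl[I(a';b')+I(a'+b';a'-b')\bigr]\le10/L .
\end{equation}

Given $V,\eta>0$ there is a $\beta>0$ with the following property. If $\mu$ has second moment at most $V$ and the bracket in~\eqref{info} is at most $\beta$, then $\mu$ is within L\'evy distance $\eta$ of a centered Gaussian law with variance in $[0,V]$. Otherwise take a weak limit of counterexamples with $\beta\to0$. Mutual information is lower semicontinuous, so in the limit $a',b'$ are independent, and so are their sum and difference. The Kac--Bernstein theorem~\cite{Kac} says that such variables are Gaussian. Dividing characteristic functions shows that $a$ is Gaussian, a contradiction.

Put $\delta'=\delta^2/16$ and $V=6/\delta'$. Choose a large $t$ with $2/t^2\le\delta'/2$, then a small $\eta$, and then $L\ge10V/\beta$. By Markov's inequality, all but a fraction $\delta'/2$ of the blocks of level $\ell$ satisfy the two conditions just stated. Obtain $v$ from $R_\ell x$ by setting to zero the other blocks and all entries of modulus above $t$. At most $\delta'm$ entries change.

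For suitable $t$ and $\eta$, each block of $v$ has symmetrized empirical law within $\delta/8$ of a centered Gaussian in the quadratic Wasserstein distance. With probability $1-o(1)$ the same block of $Ov$ is within $\delta/8+o(1)$ of that Gaussian. Sorting the absolute values then gives a $\sigma$ with $|Ov-\sigma v|\le\frac12\delta\sqrt m$. Finally, round the entries of $R_\ell x-v$ toward zero to get $z\in\cZ$. Then $R_\ell x-z$ is within $\frac14\delta\sqrt m$ of $v$, and so it is $\ell$-round.
\end{proof}

For $0<u\le1$ let
\[ \vartheta_3(u)=\max_{c\in\R}\sum_{a\in\cT}e^{-6u(a-c)^2},\qquad \vartheta_2(u)=\max_{c\in\R}\sum_{a=\pm1}e^{-6u(a-c)^2}. \]

\begin{lemma}\label{num}
We have $u^{1/4}\vartheta_3(u)\le1.002$ and $u^{1/4}(2-u)^{1/2}\vartheta_2(u)\le1.044$.
\end{lemma}

\begin{proof}
By Poisson summation, the sum of $e^{-6u(a-c)^2}$ over a lattice is largest at $c=0$. For the lattice $\sqrt2\,\mathbb Z$ this says that the mean of $\cosh(12uca)$, with weights proportional to $e^{-6ua^2}$, is at most $e^{6uc^2}$. Restricting to the three central points decreases that mean. Hence $\vartheta_3(u)=1+2e^{-12u}$.

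With $\lambda=12u$, the function $u^{1/4}\vartheta_3(u)$ has positive derivative exactly where $e^\lambda+2>8\lambda$. So its maximum is at $u=1$ or at some $\lambda\in(0.445,0.446)$. In both cases the value is below $1.002$.

For $u\le1/12$, the inequality $\cosh x\le e^{x^2/2}$ gives $\vartheta_2(u)=2e^{-6u}$, and the second expression is at most $2\sqrt2\,(24e)^{-1/4}<1$. In general $\vartheta_2$ is nonincreasing and is at most $\sum_{j\in\mathbb Z}e^{-24uj^2}$. This gives the following upper bounds, which finish the proof.
\[
\begin{array}{c|cccc}
u&[\frac1{12},\frac18]&[\frac18,\frac14]&[\frac14,\frac12]&[\frac12,1]\\[2pt]\hline
\vartheta_2(u)&1.214&1.1&1.005&1.0001\\
u^{1/4}(2-u)^{1/2}&0.815&0.936&1.030&1.0434
\end{array}\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{count}]
Take a small $\delta$ and the $L$ of Lemma~\ref{round}. For $\ell<L$ write $H=M\pi R_\ell$, where $\pi$ consists of the signed permutations of round $\ell+1$. The three factors are independent, and $M=M_\ell$ is orthogonal and block diagonal for level $\ell$. For $z\in\cZ$,
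\[ k(Hx,y)=k\bigl(\pi(R_\ell x-z),M\tp y-\pi z\bigr)\le\sum_{z'\in\cZ}k\bigl(\pi(R_\ell x-z),M\tp y-z'\bigr). \]
Suppose $v$ is $\ell$-round and $|v|,|w|\le4\sqrt m$. Since $\pi O$ is distributed as $O$, and $\pi\sigma$ as $\pi$, we have $\E_\pi k(\pi v,w)\le2e^{c\delta m}\,\E_Ok(Ov,w)$ for an absolute constant $c$. Therefore
\begin{equation}\label{haar}
\E k(Hx,y)\le6^{-m}+2e^{c\delta m}\sum_{\ell<L}\ \sum_{z,z'\in\cZ}\E\,k\bigl(O(R_\ell x-z),M\tp y-z'\bigr).
\end{equation}

Fix $\ell,z,z',R_\ell,M$, and let $s=m/2^\ell$. If $\tau$ is a coordinate of a uniform unit vector in $\R^s$, then $u=1-|\tau|$ has density at most $\sqrt s\,(u(2-u))^{(s-3)/2}$ on $[0,1]$. Let $\Theta$ be the diagonal matrix that equals an independent copy of $u$ on each block. The inequality $a^2+b^2-2\tau ab\ge u(a^2+b^2)$, applied in each block, gives
\[ \E_Ok(Ov,w)\le\E_\Theta\exp(-6v\tp\Theta v-6w\tp\Theta w). \]
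We sum this with $v=R_\ell x-z$ and $w=M\tp y-z'$.

Since $M$ commutes with $\Theta$, the sum over $y$ of $\exp(-6w\tp\Theta w)$ is at most $\prod_i\vartheta_2(\Theta_{ii})$. For the sum over $x$, complete squares to write
\[ v\tp\Theta v=\sum_iu'_i\bigl(x_i-c_i(x_{i+1},\dots,x_m)\bigr)^2 . \]
The $u_i'$ are the Cholesky pivots of $R_\ell\tp\Theta R_\ell$. They lie in $(0,1]$ and their product is $\det\Theta$. Summing over $x_1,x_2,\dots$ in turn gives at most $\prod\vartheta_3(u_i')\le1.002^m(\det\Theta)^{-1/4}$.

Apart from the factor $1.002^m$, each block thus contributes
\[ \E\bigl[u^{-s/4}\vartheta_2(u)^s\bigr]\le\sqrt s\int_0^1\frac{\bigl(u^{1/4}(2-u)^{1/2}\vartheta_2(u)\bigr)^s}{(u(2-u))^{3/2}}\,du\le O(\sqrt s)\,1.044^s . \]
Here six of the $s$ factors absorb the denominator. Summing~\eqref{haar} over $x$ and $y$ therefore gives at most
\[ 1+m^{O(1)}e^{(c\delta+2c(\delta))m}(1.002\cdot1.044)^m . \]
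Since $1.002\cdot1.044<1.047<e^{1/20}$, the proposition follows for small $\delta$.
\end{proof}

\section{Proof of Theorem~\ref{main}: lower bounds}\label{lower}

The lower bounds in (b) and (c) are cases of (a). Write $h(z)=z\tp Az$ with $A$ symmetric, so that each row of $A$ has at most $\Delta$ nonzero entries. Put
\[ \sigma(A)=\Delta^{-1/2}\sum_{i,j}|A_{ij}|,\qquad
\omega(A)=\tfrac12\Bigl(\max_{z\in\B^n}\operatorname{Re}z\tp Az-\min_{z\in\B^n}\operatorname{Re}z\tp Az\Bigr). \]
Then $\sigma(A)=\|h\|_1/\sqrt\Delta$ and $\omega(A)\le\|h\|_\K$. We prove that $\omega(A)\ge(\kappa_\K-\ep)\sigma(A)$.

The plan is as follows. Each variable $z_i$ is a fixed bounded function of a short sequence of nearly Gaussian signals. Each martingale increment of that function has a linear part and a nonlinear part. The matrix, applied to the nonlinear parts at time $t$, produces the signals at time $t+1$. The quadratic form then gains from pairing the nonlinear part at time $t$ with the linear part at time $t+1$.

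\subsection{A scalar problem}
Let $\xi_0,\dots,\xi_T$ be independent standard Gaussians in $\K$, with $\E|\xi_t|^2=1$. A \emph{rule} is a measurable $F:\K^{T+1}\to\B$ with $F(\zeta\xi)=\zeta F(\xi)$ for every unit $\zeta$. Write its martingale increments as
\[ \E[F\mid\xi_0,\dots,\xi_t]-\E[F\mid\xi_0,\dots,\xi_{t-1}]=a_t\xi_t+r_t,\qquad a_t=\E F\bar\xi_t . \]
Put $b_t=\|r_t\|_2$ and
\[ \val(F)=2\sum_{t<T}|a_{t+1}|\,b_t . \]
The same formula defines $\val$ on the unit ball of $L^2$. There it is at most $1$ and is $4$-Lipschitz.

\begin{lemma}\label{rule}
The supremum of $\val(F)$ over all $T$ and all rules is at least $\kappa_\K$.
\end{lemma}

\begin{proof}
Let $\K=\C$. Define a random walk on the circle by
\[ z_0=\xi_0/|\xi_0|,\qquad g_t=\sqrt2\operatorname{Im}(\bar z_{t-1}\xi_t),\qquad z_t=z_{t-1}e^{i\delta g_t}, \]
and let $F=z_T$. Each $g_t$ is a standard real Gaussian independent of the past. With $\rho=e^{-\delta^2/2}$ we get $\E[F\mid\xi_0,\dots,\xi_t]=\rho^{T-t}z_t$. For $t\ge1$ it follows that
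\[ a_t=\delta\rho^{T-t+1}/\sqrt2,\qquad a_t^2+b_t^2=\rho^{2(T-t)}(1-\rho^2). \]
Since $1-\rho^2\ge\delta^2\rho^2$, we have $b_t\ge a_t$. So $\val(F)\ge2\sum_{t=1}^{T-1}a_ta_{t+1}$, and this sum tends to $\delta^2\rho^3/(1-\rho^2)$ as $T\to\infty$. The limit tends to $1$ as $\delta\to0$.

Let $\K=\R$. Put $\psi(s)=(1-s^2)^{-1/2}$ and $\mu(s)=\min(1,\psi(s)/2)^{1/2}$. Take $T=2J$. For $1\le t\le J$ let $\epsilon_t=\pm1$ be a function of $|\xi_t|$ with mean $\mu(t/J)$, and let
\[ F=\operatorname{sign}\sum_{t=1}^J\epsilon_t\,\xi_{J+t}. \]
Then $a_{J+t}=\mu(t/J)\sqrt{2/(\pi J)}$. By Sheppard's formula, $\E[F\mid\xi_0,\dots,\xi_{J+t}]$ has second moment $\frac2\pi\arcsin(t/J)$. Hence, by Fatou's lemma,
\[ \liminf_{J\to\infty}\val(F)\ge\frac4\pi\int_0^1\mu\sqrt{\psi-\mu^2}\,ds
=\frac2\pi\int_0^{\sqrt3/2}\psi\,ds+\frac4\pi\int_0^{1/2}\sqrt{\frac c{1+c}}\,dc, \]
where $c=\sqrt{1-s^2}$. The last two integrals equal $\pi/3$ and $\frac12(\sqrt3-\ln(2+\sqrt3))$, so the total is $\kappa_\R$.
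\end{proof}

\subsection{Reduction to bounded matrices with small entries}
From here on, asymptotic notation refers to a sequence of matrices, of arbitrary sizes $n$, along which $\Delta\to\infty$. Estimates on entries are uniform in the indices. A matrix is \emph{bounded} if its operator norm is $O(1)$.

\begin{prop}\label{core}
Let $F$ be a rule. If $A$ is symmetric, $\|A\|\le1$, and each row has at most $\Delta$ nonzero entries, then $\omega(A)\ge\val(F)\,\sigma(A)-o(n)$.
\end{prop}

We first deduce Theorem~\ref{main}(a), for a general $A\ne0$. By polarization, $|x\tp Ay|\le2\omega(A)$ for $x,y\in\B^n$. The factorization form of Grothendieck's theorem~\cite[\S2]{Pi} then gives weights $q_i>0$ such that
\[ \sum q_i\le c\,\omega(A),\qquad A_{ij}=\sqrt{q_iq_j}\,\tilde A_{ij},\qquad\|\tilde A\|\le1, \]
where $c$ is an absolute constant.

Cut the real line into intervals of length $\lambda$, with a uniformly random shift. Group the indices into classes $J$ according to the interval containing $\ln q_i$. If $x=|\ln(q_i/q_j)|$, then $i$ and $j$ are separated with probability at most $x/\lambda$, while $|A_{ij}|\le e^{-x/2}(q_i+q_j)|\tilde A_{ij}|$. Since $xe^{-x/2}\le1$ and $\sum_j|\tilde A_{ij}|\le\sqrt\Delta$, some shift gives principal submatrices $A_J$ with
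\[ \sum_J\sigma(A_J)\ge\sigma(A)-\frac2\lambda\sum q_i . \]
Multiplying the variables of each class by an independent random sign shows that $\omega(A)\ge\sum_J\omega(A_J)$.

The proposition holds along every sequence, so its error is at most $\ep'n$ once $\Delta\ge\Delta_0(\ep',F)$. Apply it to each $A_J/\max_{i\in J}q_i$, and note that $|J|\max_{i\in J}q_i\le e^\lambda\sum_{i\in J}q_i$. We obtain
\[ \omega(A)\ge\val(F)\,\sigma(A)-c\,(2/\lambda+\ep'e^\lambda)\,\omega(A). \]
Choose $F$ by Lemma~\ref{rule}, then $\lambda$ large, then $\ep'$ small. This proves (a).

It remains to prove the proposition, and in doing so we may pass to subsequences. Call a sequence of matrices $S$ with $\|S\|_2=O(\sqrt n)$ \emph{nearly sparse} if, for every $\ep>0$, it is eventually within $\ep\sqrt n$ in $\|\cdot\|_2$ of matrices with $O_\ep(1)$ nonzero entries in each row and column. By Cauchy--Schwarz, such an $S$ satisfies
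\begin{equation}\label{sparse}
\sum|S_{ij}M_{ij}|=o(n)\quad\text{whenever }\|M\|_2=O(\sqrt n)\text{ and }\max|M_{ij}|=o(1).
\end{equation}

\begin{lemma}\label{split}
Along a subsequence $A=B+S$, where $S$ is nearly sparse, $B$ is symmetric, $\|B\|\le2$, and the entries of $B$ are $o(1)$.
\end{lemma}

\begin{proof}
Let $A_\eta$ retain the entries of $A$ of modulus above $\eta$. It has at most $\eta^{-2}$ nonzero entries in each row and column, and is bounded for fixed $\eta$. Pass to a subsequence along which $\|A_{1/k}\|_2^2/n$ converges for each $k$. The limits are nondecreasing in $k$ and at most $1$. So if $\eta\to0$ slowly enough, then $S_0=A_\eta$ satisfies $\lim_k\limsup\|S_0-A_{1/k}\|_2^2/n=0$. In particular $S_0$ is nearly sparse.

Let $\Pi$ be the nearest point map, for $\|\cdot\|_2$, onto the convex set $\{\|M\|\le1\}$. It truncates singular values at $1$, is $1$-Lipschitz, and commutes with transposition. On bounded matrices it is a uniform limit, in operator norm, of maps $M\mapsto Mp(M^*M)$ with $p$ a polynomial. Hence each $\Pi(A_{1/k})$ is nearly sparse, and so is $S_1=\Pi(S_0)$.

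Using $\Pi(A)=A$ and then~\eqref{sparse},
\[ \|A-S_0\|_2^2\ge\|A-S_1\|_2^2=\|A-S_0\|_2^2+\|S_0-S_1\|_2^2+o(n). \]
So all but $o(n)$ rows of $S_0-S_1$ have length $o(1)$. Obtain $B$ from $A-S_1$ by setting the exceptional rows and columns to zero. Then $\|A-B-S_1\|_2^2=o(n)$, and $B$ has the required properties.
\end{proof}

Let $W_{ij}=\Delta^{-1/2}$ where $A_{ij}\ne0$, and $W_{ij}=0$ elsewhere. The rows of $W$ have length at most $1$. Thus $\sigma(A)\le n$, and~\eqref{sparse} gives
\begin{equation}\label{sig}
\sigma(A)\le\sum|B_{ij}|W_{ij}+o(n).
\end{equation}

\subsection{The covariance of the signals}
Fix $\gamma\in(0,1)$. By Brouwer's theorem on the cube $[\gamma,(\gamma^2+4/\gamma)^{1/2}]^n$, there are numbers $d_i$ in that interval with
\[ d_i^2=\gamma^2+\sum_j|B_{ij}|^2/d_j . \]
Put $D=\operatorname{diag}(d_i)$ and
\begin{equation}\label{Gamma}
\Gamma=D^{-1}(B^*D^{-1}B+\gamma^2I)D^{-1}.
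\end{equation}
This matrix is positive definite with unit diagonal, and $D^{\pm1},\Gamma^{\pm1}$ are bounded. It will be the covariance of the signals. The matrix $Q$ in the next lemma will be the covariance of a nonlinear function of them.

\begin{lemma}\label{cov}
Let $Q_{ij}=\sum_{k\ge1}c_k|\Gamma_{ij}|^{2k}\Gamma_{ij}$, where $(c_k)$ is a finitely supported probability vector. There is a bounded matrix $C$ over $\K$ such that $CQC^*=D^{-1}$, the entries of $BC$ are $o(1)$, and the following trace is real and satisfies
\[ \tr(C^*B^*D^{-1}BQ)\ge\sigma(A)-\gamma^{3/2}n-o(n). \]
\end{lemma}

\begin{proof}
Let $\Psi_k$ be entrywise multiplication by $(\Gamma_{ij}^k)$. Its adjoint $\Psi_k^*$ is entrywise multiplication by the conjugate matrix. By Schur's product theorem both maps are positive, and both fix diagonals. Put $\Lambda=D^{1/2}\Gamma D^{1/2}$ and
\[ \Sigma=D^{1/2}QD^{1/2}=\sum_kc_k\Psi_k^*\Psi_k(\Lambda),\qquad C=D^{-1/2}\Sigma^{-1/2}D^{1/2}. \]
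The eigenvalues of $\Sigma$ lie between the extreme eigenvalues of $\Lambda$, hence in a fixed compact subinterval of $(0,\infty)$. So $C$ is bounded, and $CQC^*=D^{-1}$.

Since $|Q_{ij}|\le|\Gamma_{ij}|^2$, the rows and columns of $\Sigma$ have $\ell_1$ norm $O(1)$. The same then holds for any fixed polynomial in $\Sigma$. Such polynomials approximate $\Sigma^{-1/2}$ in operator norm, uniformly along the sequence. Therefore the entries of $BC$ are $o(1)$.

By~\eqref{Gamma}, the trace equals
\[ \tr(\Lambda\Sigma^{1/2})-\gamma^2\tr(D^{-1}\Sigma^{1/2}). \]
The subtracted term is at most $\gamma^{3/2}n$, because $(\Sigma^{1/2})_{ii}\le d_i^{1/2}$ and $d_i\ge\gamma$.

For the first term we use two standard facts~\cite{Bh}. The square root is operator concave. Also $\Psi(Y)^{1/2}\succeq\Psi(Y^{1/2})$ for every unital positive map $\Psi$ and every $Y\succeq0$; this follows from Kadison's inequality and operator monotonicity of the square root. Thus
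\[ \tr(\Lambda\Sigma^{1/2})\ge\sum_kc_k\tr\Bigl(\Lambda\,\Psi_k^*\bigl(\Psi_k(\Lambda)^{1/2}\bigr)\Bigr)=\sum_kc_k\tr\bigl(\Psi_k(\Lambda)^{3/2}\bigr)\ge\sum_id_i^{3/2}. \]
The last step is Jensen's inequality, since $\Psi_k(\Lambda)$ has diagonal $(d_i)$.

Finally, by Cauchy--Schwarz and $d_jd_i^{1/2}\le\frac23d_j^{3/2}+\frac13d_i^{3/2}$,
\[ \sum|B_{ij}|W_{ij}\le\Bigl(\sum\frac{|B_{ij}|^2}{d_jd_i^{1/2}}\Bigr)^{1/2}\Bigl(\sum W_{ij}^2\,d_jd_i^{1/2}\Bigr)^{1/2}\le\sum_id_i^{3/2}. \]
Now apply~\eqref{sig}.
\end{proof}

\subsection{Wick calculus}
We work with complex-valued polynomials in finitely many independent standard real Gaussians $g_j$. For a tensor $f$ with $k$ legs, let
\[ \mathcal I(f)=\sum f_{j_1\dots j_k}\,{:}g_{j_1}\cdots g_{j_k}{:} \]
be the associated Wick polynomial. We use the following facts from~\cite{Ja}. It has mean zero if $k\ge1$. Polynomials of different orders $k$ are orthogonal. Its $L^q$ norm is $O_{k,q}(\|f\|_2)$. Finally, the \emph{product formula} expresses $\mathcal I(f_1)\cdots\mathcal I(f_p)$ as a sum over the partial matchings of the legs that join no tensor to itself; the term of a matching is $\mathcal I$ of the contracted tensor.

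For $k\ge2$ let $\|f\|_*$ be the largest operator norm of a matrix obtained by dividing the legs of $f$ into two nonempty groups. A \emph{field} is a random vector $X$ with $X_i=\sum_{k=1}^{O(1)}\mathcal I(f_{k,i})$ for $i\le n$, with specified kernels $f_{k,i}$.
\begin{itemize}
\item It is \emph{tame} if $\|\sum_ie_i\otimes f_{k,i}\|_*=O(1)$ for all $k$.
\item It is \emph{thin} if it is tame and $\|f_{k,i}\|_*=o(1)$ for all $k\ge2$.
\end{itemize}
Tameness is preserved by sums, conjugation and bounded matrices. If $X,Y$ are tame, then their kernels have $\|f_{k,i}\|_2=O(1)$ and the matrix $\E XY\tp$ is bounded.

The \emph{Wick product} $X\diamond Y$ is formed in each coordinate from the bilinear operation $\mathcal I(f)\diamond\mathcal I(f')=\mathcal I(f\otimes f')$. For matrices, write $M\approx M'$ if $\|M-M'\|_2^2=o(n)$. Among bounded matrices this relation respects both ordinary and entrywise products, and it implies $\tr M=\tr M'+o(n)$.

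\begin{lemma}\label{wick}
Let $X^1,\dots,X^p,Y^1,\dots,Y^q$ be thin, with $p,q\ge2$ fixed. Put $P=X^1\diamond\dots\diamond X^p$ and $P'=Y^1\diamond\dots\diamond Y^q$.
\begin{enumerate}
\item[(i)] $P$ is tame, and $MP$ is thin for every bounded $M$ with entries $o(1)$.
\item[(ii)] For every thin $Y$, the entries of $\E YP\tp$ are $o(1)$.
\item[(iii)] Wick's formula holds up to $o(1)$ in $L^2$. That is, $X^1_i\cdots X^p_i$ is within $o(1)$ of the sum, over partial matchings of $\{1,\dots,p\}$, of $\prod_{\{a,b\}}\E X_i^aX_i^b$ times the Wick product of the unmatched factors.
\item[(iv)] $\E PP'^{\mathsf T}\approx\bigl(\sum_\pi\prod_a\E X^a_iY^{\pi(a)}_j\bigr)_{i,j}$, where $\pi$ runs over the bijections from $\{1,\dots,p\}$ to $\{1,\dots,q\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that if $\|\sum_ie_i\otimes f_i^a\|_*\le c$ for $a=1,\dots,p$, then
\begin{equation}\label{cut}
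\Bigl\|\sum_i\beta_i\,f_i^1\otimes\dots\otimes f_i^p\Bigr\|_*\le c^p\max|\beta_i| .
\end{equation}
Divide the legs into nonempty left and right groups. Since $p\ge2$, one factor has a left leg and a different factor has a right leg. View these two factors as matrices $M_i$ and $M_i'$, and the product of the others as a matrix $M_i''$. By hypothesis the block row $(M_i)_i$ and the block column $(M'_i)_i$ have norm at most $c$, and $\|M_i''\|\le c^{p-2}$. The matrix to be estimated is
\[ \sum_i(M_i\otimes I\otimes I)\,(\beta_i\,I\otimes I\otimes M_i'')\,(I\otimes M_i'\otimes I). \]
This is a block row times a block diagonal times a block column, which proves~\eqref{cut}.

(i) For tameness, apply~\eqref{cut} with the additional factor $e_i$ and with $\beta_i=1$. For thinness, take $\beta$ to be a row of $M$.

(ii) By the product formula, an entry is a sum of $O(1)$ complete contractions of a kernel $f$ of $Y$ with a tensor product of at least two kernels. Each of these is $O(\|f\|_*)$.

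(iii) Expand by the product formula. Suppose a matching joins some, but not all, of the legs of a kernel $f$ to a kernel $f'$. The contraction of these two has $\|\cdot\|_2$ at most $\|f\|_*\|f'\|_2=o(1)$. Contract the remaining kernels with it one at a time. By Cauchy--Schwarz each step multiplies this norm by $O(1)$, so the term is $o(1)$. All other matchings pair off whole kernels, and they add up to the stated sum.

(iv) The argument for (iii) shows that corresponding entries differ by $o(1)$. It therefore suffices to show that the rows on both sides have $\ell_1$ norm $O(1)$. On the right this follows from Cauchy--Schwarz, as each term is an entrywise product of at least two bounded matrices. On the left, \eqref{cut} and the argument for (ii) give $\E[P_i\sum_j\beta_jP'_j]=O(\max|\beta_j|)$ for every $\beta$.
\end{proof}

\subsection{The iteration}
We now prove Proposition~\ref{core}. Fix $\ep>0$, and truncate the Hermite expansion of $F$ to a polynomial $p$ with $\|p-F\|_2\le\ep$. With $a_t,b_t$ now referring to $p$, write
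\[ p=\sum_{t=0}^T(a_t\xi_t+b_t\varphi_t),\qquad\|\varphi_t\|_2=1 . \]
Here $\varphi_t$ is a combination of Wick monomials in $\xi_0,\dots,\xi_t$ and their conjugates, each involving time $t$. Because $p(\zeta\xi)=\zeta p(\xi)$, each monomial has odd degree $2k+1\ge3$. If $\K=\C$, exactly $k$ of its factors are conjugated. (If $b_t=0$, choose any $\varphi_t$ of this form.)

\emph{The Gaussian model.} Let $G_0,\dots,G_T$ be independent, each equal to $\Gamma^{1/2}$ times a standard Gaussian vector in $\K^n$. Apply $\varphi_t$ in each coordinate. Wick's formula gives
\begin{equation}\label{model}
\E\,\varphi_s(G)\varphi_t(G)^*=1_{s=t}\,Q_t .
\end{equation}
The matrix $Q_t$ has the form in Lemma~\ref{cov}, with $c_k$ the squared norm of the part of $\varphi_t$ of degree $2k+1$. If $\K=\C$, then also $\E\,\varphi_s(G)\varphi_t(G)\tp=0$. Let $C_t$ be the matrix that the lemma provides for $Q_t$.

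\emph{The signals.} Let $\zeta_0,\dots,\zeta_{T-1}$ be units, and let $g^0,\dots,g^T$ be independent standard Gaussian vectors in $\K^n$. Define
\[ X_0=\Gamma^{1/2}g^0,\qquad P_t=\varphi_t^\diamond(X_0,\dots,X_t),\qquad X_{t+1}=D^{-1}\bigl(\zeta_t\,\overline{BC_tP_t}+\gamma g^{t+1}\bigr). \]
The notation $\varphi_t^\diamond$ means that each Wick monomial is replaced by the corresponding $\diamond$-product. By Lemma~\ref{wick}(i) and induction, each $X_t$ is thin and each $P_t$ is tame.

We claim that, up to $\approx$, the second moment matrices $\E X_sX_t^*$ and $\E X_sX_t\tp$ are those of the $G_t$, and the matrices $\E P_sP_t^*$ and $\E P_sP_t\tp$ are those of the $\varphi_t(G)$.

Suppose this is known for $X_0,\dots,X_t$. Lemma~\ref{wick}(iv), which is an equality for Gaussian vectors, gives it for $P_0,\dots,P_t$. The $P_s$ are orthogonal to all linear functions of the underlying Gaussians. So by~\eqref{model}, both second moments of $X_{t+1}$ with an earlier $X_s$ are $\approx0$. Since $B$ is symmetric and $C_tQ_tC_t^*=D^{-1}$,
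\[ \E X_{t+1}X_{t+1}^*\approx D^{-1}\bigl(\overline{BD^{-1}B^*}+\gamma^2I\bigr)D^{-1}=\Gamma . \]
If $\K=\C$, then also $\E X_{t+1}X_{t+1}\tp\approx0$. This proves the claim.

\emph{The value of the form.} Put $Z=\sum_t(a_tX_t+b_tP_t)$ and expand $\E Z\tp AZ$. By the claim, the terms with two $X$'s or two $P$'s add up to $e+o(n)$, where $e$ does not depend on the units $\zeta_t$.

For the mixed terms use $A=B+S$. Lemma~\ref{wick}(ii) and~\eqref{sparse} give $\E X_s\tp SP_t=o(n)$. Also $\E X_0\tp BP_t=0$, and
\[ \E X_{s+1}\tp BP_t=\zeta_s\tr\bigl(C_s^*B^*D^{-1}B\;\E P_tP_s^*\bigr)=1_{s=t}\,\zeta_t\tau_t+o(n), \]
where $\tau_t=\tr(C_t^*B^*D^{-1}BQ_t)$ is the trace of Lemma~\ref{cov}. Hence
\[ \E Z\tp AZ=e+2\sum_{t<T}\zeta_ta_{t+1}b_t\tau_t+o(n). \]
Run the construction twice, with $\zeta_ta_{t+1}=\pm|a_{t+1}|$, and call the results $Z_\pm$. Then
\begin{equation}\label{energy}
\tfrac12\operatorname{Re}\bigl(\E Z_+\tp AZ_+-\E Z_-\tp AZ_-\bigr)\ge\val(p)\,\sigma(A)-\gamma^{3/2}n-o(n).
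\end{equation}

\emph{Rounding.} Let $Z$ be either of $Z_\pm$. By the claim, for all but $o(n)$ indices $i$ the second moments of $(X_{0,i},\dots,X_{T,i})$ are within $o(1)$ of those of $\xi$. Consider such indices. Taking expectations in Lemma~\ref{wick}(iii) shows that all joint moments converge to those of $\xi$. The same formula, by induction on the degree, gives $\|Z_i-p(X_{0,i},\dots,X_{T,i})\|_2=o(1)$. So $Z_i$ converges in law to $p(\xi)$. Moreover $\E|Z_i|^4=O(1)$ for every index $i$.

Let $z_i$ be the point of $\B$ nearest to $Z_i$. Since $p$ is within $\ep$ of the $\B$-valued function $F$, we obtain $\E|Z-z|^2\le\ep^2n+o(n)$. Also $\E|Z|^2\le n+o(n)$. As $\|A\|\le1$, it follows that
\[ \E\,|Z\tp AZ-z\tp Az|\le2\ep n+o(n). \]
Combine this with~\eqref{energy}, $\val(p)\ge\val(F)-4\ep$ and $\sigma(A)\le n$. The result is
\[ \omega(A)\ge\val(F)\,\sigma(A)-(6\ep+\gamma^{3/2})n-o(n). \]
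Since $\ep$ and $\gamma$ are arbitrary, this proves Proposition~\ref{core}, and with it Theorem~\ref{main}. \qed

\section{Discussion}

\subsection{Why the two fields differ}
A rule has value near $1$ only if the linear and nonlinear parts of its increments stay balanced. A walk on the circle can keep this balance indefinitely. A martingale in $[-1,1]$ stops when it reaches an endpoint. In our real rule the last increments are carried by a small fraction of the coordinates and are mostly nonlinear. Some loss is unavoidable, because Sections~\ref{upper} and~\ref{lower} together show that every real rule has value at most $0.979$.

\subsection{The Gale--Berlekamp constant}
We do not know whether $N_\R(K_{n,n})/n^{3/2}$ converges. Any real rule of value above $\kappa_\R$ would improve the lower bound with no other change to the proof. For a Haar orthogonal matrix $O$, the maximum of $y\tp Ox$ over sign vectors is at most $(\sqrt{15}/4+o(1))n$ with high probability~\cite{GLPV}, and $\sqrt{15}/4=0.968\ldots$ We expect that normalized sign matrices can match this, but our argument does not reach it.

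\subsection{Higher degree}
For $d$-linear forms with unit coefficients, the upper bound $(1+o(1))n^{(d+1)/2}$ is known~\cite{PR}. It is natural to ask whether it is sharp over $\C$ for every $d$. Fixing $d-2$ groups of variables at random and applying Theorem~\ref{main}(a) loses a constant factor, because the remaining coefficients no longer have equal moduli.

\end{document}
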